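\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\tr}{\on{tr}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\C}{\mathbb C}
\newcommand{\Ad}{\mathbb A}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathcal Q}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathbf D}
\newcommand{\T}{\mathsf T}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}

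\begin{document}

\title{A Capelli type duality for automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $(GL_M,GL_N)$ duality for cusp forms over $\mathbb F_q(t)$ with
arbitrary ramification, and prove that the Langlands correspondence turns it into
the Fourier transform of $\ell$-adic sheaves. The same construction gives an
equivalence between categories of automorphic sheaves attached to two dual Gaudin models.
\end{abstract}
\maketitle

\section{Introduction}

Let $X=(x_{ia})$ be an $M\times N$ matrix of independent variables, and let
$D=(\partial_{ia})$ be the matrix of the partial derivatives. Let
$Z=\on{diag}(z_1,\dots,z_N)$ and $\La=\on{diag}(\la_1,\dots,\la_M)$.
The Capelli type identity of Mukhin, Tarasov and Varchenko \cite{MTV} is the equality
of row determinants
\begin{equation}\label{mtv}
\prod_{a=1}^N(u-z_a)\ \on{rdet}\Big((\partial_u-\la_i)\delta_{ij}-
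\sum_{a=1}^N\frac{x_{ja}\partial_{ia}}{u-z_a}\Big)=
\on{rdet}\begin{pmatrix}u-Z&X^t\\ D&\partial_u-\La\end{pmatrix}.
\end{equation}
It implies that the $\gl_M$ Gaudin model with $N$ sites and the $\gl_N$ Gaudin model
with $M$ sites have the same Bethe algebra. An eigenvector of this algebra defines two
scalar differential operators, of orders $M$ and $N$. Each of them is the Fourier
transform of the adjoint of the other.

\medskip

This can be read in terms of the Langlands correspondence. The Gaudin Hamiltonians
are differential operators on the moduli space of trivial bundles on $\mathbb P^1$ with
a level structure, and the scalar operator is a Langlands parameter \cite{F}. The Fourier
transform of parameters does not come from a homomorphism of dual groups; even the rank of
the transform depends on the ramification. Identity \eqref{mtv} suggests that it has
nevertheless a simple counterpart on the automorphic side.

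Over a finite field the question is precise. Let $\pi$ be a cuspidal automorphic
representation of $GL_M$ over $\mathbb F_q(t)$. By \cite{Laf}, it corresponds to an
irreducible $\ell$-adic sheaf $\rho$. Apart from a trivial exception, the Fourier--Deligne
transform $\hat\rho$ is an irreducible sheaf of some rank $N$, see \cite{La1}. So
there is a cuspidal representation $\hat\pi$ of $GL_N$ which corresponds to $\hat\rho$.
How are the cusp forms in $\hat\pi$ obtained from the cusp forms in $\pi$?

\medskip

Three lines of earlier work come close to this question. The first one studies the
Fourier transform and the middle convolution \cite{K2} on moduli spaces of connections, where
they become the Harnad duality, see \cite{H}, \cite{Ya}, \cite{B}, \cite{Do}.
The second one extends the equality of Bethe algebras to irregular singularities, to
superalgebras and to other modules, see \cite{VY}, \cite{HM}, \cite{FRU}. It concerns
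commuting Hamiltonians rather than automorphic forms and Hecke operators.
The third one constructs the automorphic forms of particular rigid local
systems, see \cite{HNY}, \cite{Yu}.

\medskip

In this paper we answer the question for all ranks, all $q$, and arbitrary ramification at
all places. A globally generated bundle of rank $M$ and degree $d$ with a level structure
can be described by three matrices $e,T,X$ of sizes $(M+N)\times d$, $d\times d$, $N\times M$.
Thus a cusp form $\phi\in\pi$ defines functions $\phi_d(e,T,X)$, $d\ge0$. Let $\psi$ be
a nontrivial additive character of $\mathbb F_q$. We prove that if $\phi$ is a newform, in
the sense specified in Section \ref{dual sec}, then the functions
\begin{equation}\label{new}
\hat\phi_d(e,S,Y)=\frac{(-1)^d}{q^{(d^2+MN+(M-N)d)/2}}
\sum_{T,X}\phi_d(e,T,X)\,\psi(\tr XY-\tr TS)
\end{equation}
are defined in the same way by a cusp form $\hat\phi$ on $GL_N$. This form belongs to
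$\hat\pi$, and $\phi\mapsto\hat\phi$ is an isometry between the spaces of newforms of $\pi$
and $\hat\pi$, see Theorem \ref{dual} and Corollary \ref{isometry}.
For $d=0$ formula \eqref{new} is the Fourier transform on the space of $N\times M$
matrices, which is the space appearing in \eqref{mtv}. The matrix on the right of
\eqref{mtv} reappears in Section \ref{cap}.

Formula \eqref{new} also makes sense for $\ell$-adic sheaves and for $\mathcal D$-modules.
For the level structures of \cite{MTV} and generic local monodromy, it gives an
equivalence between categories of sheaves on moduli stacks of bundles of ranks $M$ and $N$.
The equivalence replaces a Hecke eigenvalue by its Fourier transform, see Theorem \ref{geom}.

\medskip

We use Lafforgue's theorem in the proof of Theorem \ref{dual}; Theorem \ref{geom} does not
depend on any Langlands correspondence. Several ideas are borrowed.
The passage from bundles to coherent sheaves, where Hecke operators become constant terms,
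is due to Laumon \cite{La2}, see also \cite{FGV}. Lusztig \cite{Lu} showed that the Fourier
transform which reverses arrows of a quiver commutes with such constant terms.
Proposition \ref{power} is a form of a known result of Springer \cite{S} and Letellier \cite{Le}.
The new point is that bundles of rank $M$ and bundles of rank $N$ can be described by
matrices in such a way that the equations on each side are Fourier dual to the gauge
transformations on the other side.

\medskip

Section \ref{id sec} contains identities for functions of matrices.
In Section \ref{cusp sec} we apply them to cusp forms, and in Section \ref{geom sec} to sheaves.

\section{Identities}\label{id sec}

\subsection{The main identity}
Let $k=\mathbb F_q$, let $k_r$ be its extension of degree $r$, and let $\Tr:k_r\to k$ be the
trace. Fix a nontrivial character $\psi:k\to\C^\times$, a prime $\ell\nmid q$, and an
isomorphism $\Ql\simeq\C$.

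Consider $k$-vector spaces $V,W,P$ of dimensions $M,N,M+N$ and linear maps
\[
\al,\la:P\to V,\qquad \beta,\zeta:P\to W,
\]
where $\al$ and $\beta$ are surjective. We distinguish three types of such collections.
\begin{enumerate}
\item[(a)] $V=0$, $P=W$, $\beta=1$, and $\zeta=Z$ is an arbitrary square matrix.
\item[(b)] $W=0$, $P=V$, $\al=1$, and $\la=\La$ is an arbitrary square matrix.
\item[(c)] The determinants of $t\beta-\zeta:\ker\al\to W$ and $t\al-\la:\ker\beta\to V$,
which are polynomials in $t$, are nonzero constants.
\end{enumerate}
A {\it datum} $\D$ is a direct sum of three collections, possibly zero, of types (a), (b), (c).
The {\it dual datum} $\D^\vee$ is obtained by interchanging $(V,\al,\la)$ and $(W,\beta,\zeta)$.
The summand of type (c) is needed only for sheaves with slopes greater than one at infinity.

Fix a datum and an integer $d\ge0$. Consider variables
\[
e\in\Hom(k^d,P),\qquad T\in\End(k^d),\qquad X\in\Hom(V,W).
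\]
An element $g\in GL_d(k)$ sends $(e,T,X)$ to $(eg^{-1},gTg^{-1},X)$.
Let $\A_d=\A_d(\D,\psi)$ be the space of invariant complex functions $f(e,T,X)$ which vanish unless
\begin{equation}\label{supp}
\beta eT=\zeta e+X\al e,
\end{equation}
and which satisfy
\begin{equation}\label{equiv}
f(e,\,T+b\al e,\,X+\beta eb)=\psi(\tr\la eb)\,f(e,T,X),\qquad b\in\Hom(V,k^d).
\end{equation}
The substitution in \eqref{equiv} preserves equation \eqref{supp}.
For $S\in\End(k^d)$ and $Y\in\Hom(W,V)$ set
\[
(\F f)(e,S,Y)=q^{-(d^2+MN)/2}\sum_{T,X}f(e,T,X)\,\psi(\tr XY-\tr TS).
\]

Let $\HH_r$ be the space of conjugation invariant functions on $\End(k^r)$. For $h\in\HH_r$ set
\[
\hat h(Q)=q^{-r^2/2}\sum_{Q'}h(Q')\,\psi(-\tr QQ').
\]
For $f\in\A_{d+r}$, $Q\in\End(k^r)$ and $h\in\HH_r$ define
\begin{align*}
(R_rf)(e,T,X;Q)&=\sum_{e',\,n}f\Big((e,e'),\begin{pmatrix}T&n\\0&Q\end{pmatrix},X\Big),\\
(R'_rf)(e,T,X;Q)&=\sum_{n}f\Big((0,e),\begin{pmatrix}Q&n\\0&T\end{pmatrix},X\Big),\\
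\T(h)f&=\frac1{q^{dr}|GL_r(k)|}\sum_Qh(Q)\,(R_rf)(\,\cdot\,;Q).
\end{align*}
Here $e'$ runs over $\Hom(k^r,P)$, and $n$ runs over all blocks of the appropriate size.
Restricting \eqref{supp} to $k^d\subset k^{d+r}$, and taking $b$ with image in $k^d$, we
see that $\T(h)f\in\A_d$. In Lemma \ref{hecke} we identify $\T(h)$ with a Hecke operator.

\begin{theorem}\label{main}
The map $\F$ is an isomorphism $\A_d(\D,\psi)\to\A_d(\D^\vee,\bar\psi)$. Its inverse is
the map $\F$ attached to $(\D^\vee,\bar\psi)$. For $h\in\HH_r$ we have
\[
\T(h)\,\F=\F\,\T(\hat h).
\]
Moreover, $R'_rf=0$ if and only if $R'_r\F f=0$.
\end{theorem}

The proof is given in Section \ref{proofs}.

\subsection{The Fourier transform of power sums}
A matrix $Q\in\End(k^r)$ is a $k[t]$-module, that is, a torsion sheaf on the affine line.
The space $\HH=\bigoplus_r\HH_r$ is the Hall algebra, with the product
\[
(hh')(Q)=\sum_{Q'\subset Q}h(Q')\,h'(Q/Q'),
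\]
where the sum is over submodules. For a closed point $z$ of the affine line, let
$h_{z,m}$ be the characteristic function of the modules of length $m$ supported at $z$.
The algebra $\HH$ is the tensor product over $z$ of copies of the algebra of symmetric
functions, and $h_{z,m}$ are the complete symmetric functions. The characteristic function
of the zero $r\times r$ matrix is $q^{-r(r-1)/2}$ times the $r$-th elementary symmetric
function at $z=0$. See \cite[III, (3.4) and \S4, Example 1]{M}.

Let $p_{z,m}$ be the power sums,
\[
\sum_{m\ge0}h_{z,m}\,\xi^m=\exp\sum_{m\ge1}p_{z,m}\,\xi^m/m .
\]
For $u\in k_r$ lying over $z$ set $p_r[u]=p_{z,\,r/\deg z}\in\HH_r$. These elements generate $\HH$.

\begin{prop}\label{power}
The map $h\mapsto\hat h$ is an automorphism of the algebra $\HH$, and
\[
\widehat{p_r[v]}=(-1)^{r-1}q^{-r/2}\sum_{u\in k_r}\psi(-\Tr uv)\,p_r[u].
\]
\end{prop}

This is the commutation of the Fourier transform with Deligne--Lusztig induction
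\cite{S}, \cite{Le}. In Section \ref{proofs} we recall a proof which is valid for every $q$.

\subsection{A relation to the Capelli identity}\label{cap}
Let $\D$ have no summand of type (c). The space $\A_0$ consists of all functions of $X$,
and $R_1$ maps $\A_1$ to functions of $X$ and $u\in k$. Let $R_1^*$ be the adjoint map
with respect to the counting measures. Then for all $v\in k$ and $Y\in\Hom(W,V)$ we have
\begin{equation}\label{finite capelli}
R_1R_1^*\ \psi(uv-\tr XY)=
\Big|\ker\begin{pmatrix}u-Z&X\\ Y&v-\La\end{pmatrix}\Big|\ \psi(uv-\tr XY).
\end{equation}
Indeed, $R_1R_1^*$ is the sum over $e=(c,w)\in V\oplus W$ of the orthogonal projectors
onto the functions of $(u,X)$ satisfying \eqref{supp} and \eqref{equiv}. Such a projector
multiplies $\psi(uv-\tr XY)$ by $1$ if $(u-Z)w=Xc$ and $(v-\La)c=Yw$, and by $0$ otherwise.

Thus the normally ordered symbol of a product of two Hecke operators is the number of null
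vectors of the block matrix in \eqref{mtv}. This number is the finite field
analogue of $|\det|^{-1}$.

\subsection{Proofs of Theorem \ref{main} and Proposition \ref{power}}\label{proofs}
\begin{proof}[Proof of Theorem \ref{main}]
Make the substitution \eqref{equiv} in the sum which defines $\F f$. We find that
\eqref{equiv} holds if and only if
\[
\F f=\psi\big(\tr\,(\la e+Y\beta e-\al eS)b\big)\,\F f\qquad\text{for all }b.
\]
This means that $\F f$ vanishes unless $\al eS=\la e+Y\beta e$, which is equation
\eqref{supp} for $\D^\vee$. By Fourier inversion, the transform attached to
$(\D^\vee,\bar\psi)$ is inverse to $\F$. Hence, by symmetry, $f$ is supported on \eqref{supp}
if and only if $\F f$ satisfies \eqref{equiv} for $(\D^\vee,\bar\psi)$.
Since $\F$ commutes with $GL_d(k)$, the first two statements follow.

Now sum $\F f$ over the upper right block of $S$. This gives the factor $q^{dr}$
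and forces the lower left block of $T$ to vanish. For block upper triangular $T$ and $S$,
the trace $\tr TS$ depends only on the diagonal blocks. Since
$dr-(d+r)^2/2=-(d^2+r^2)/2$, we obtain
\begin{equation}\label{res}
R_r\F=(\F\otimes\F_r)R_r,\qquad R'_r\F=(\F\otimes\F_r)R'_r,
\end{equation}
where $\F_r$ is the transform $h\mapsto\hat h$ in the variable $Q$.
This implies the remaining statements.
\end{proof}

\begin{proof}[Proof of Proposition \ref{power}]
The product $hh'$ is a sum over subspaces of functions supported on block triangular matrices
and depending only on the diagonal blocks. The computation leading to \eqref{res}
shows that $\widehat{hh'}=\hat h\hat h'$.

Let $\tilde{\mathfrak g}$ be the variety of pairs consisting of $Q\in\gl_r$ and a
$Q$-stable complete flag. Let $\mathfrak t$ be the space of diagonal matrices, and let
$\nu:\tilde{\mathfrak g}\to\gl_r\times\mathfrak t$ record $Q$ and its ordered eigenvalues.
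The map $\nu$ is proper, small, and birational onto its image.
So $\mathcal S=\nu_!\Ql$ is, up to shift, the intersection complex of the image. In particular,
it is geometrically simple and equivariant for the action of $S_r$ on $\mathfrak t$.
For $w\in S_r$ let $G_w(Q,u)$ be the trace of the $w$-twisted Frobenius on $\mathcal S$.
If $w$ has cycle type $(r_1,\dots,r_j)$, then $u\in k_{r_1}\times\dots\times k_{r_j}$.
If $w$ is an $r$-cycle, we write $G_r$.

Factor $\nu$ through partial flags. The two resulting actions of
$S_{r_1}\times\dots\times S_{r_j}$ on $\mathcal S$ agree over the regular semisimple
matrices, hence everywhere. Therefore $G_w(\cdot,u)=\prod_iG_{r_i}(\cdot,u_i)$ in $\HH$.
The $S_r$-invariant part of the direct image of $\mathcal S$ to $\gl_r$ is the constant sheaf, so
$\frac1{r!}\sum_{w,u}G_w(\cdot,u)$ is the constant function $1_r$. Consequently,
\begin{equation}\label{exp}
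\exp\sum_{r\ge1}\frac1r\sum_{u\in k_r}G_r(\cdot,u)=\sum_{r\ge0}1_r
=\exp\sum_{r\ge1}\frac1r\sum_{u\in k_r}p_r[u].
\end{equation}
Both $G_r(\cdot,u)$ and $p_r[u]$ depend only on the closed point $z$ under $u$, and
vanish on modules not supported at $z$. Hence $G_r(\cdot,u)=p_r[u]$.

The fibre of $\tilde{\mathfrak g}$ over a flag is a subspace of $\gl_r\times\mathfrak t$
which is its own orthogonal complement for the form $\sum_iu_iv_i-\tr QQ'$. So $\mathcal S$ is isomorphic
to its unitarily normalized Fourier transform. Since $\mathcal S$ is simple, the isomorphism
respects the action of $S_r$ up to a character. Taking traces, we get the required formula
with some sign $\varepsilon_r$ in place of $(-1)^{r-1}$. In particular,
$\sum_v\widehat{p_r[v]}=\varepsilon_rq^{r/2}p_r[0]$. On the other hand, $\hat1_r$ is
$q^{r/2}$ times the $r$-th elementary symmetric function at $z=0$. Applying the Fourier
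transform to \eqref{exp}, we obtain $\varepsilon_r=(-1)^{r-1}$.
\end{proof}

\section{The $(GL_M,GL_N)$ duality and cusp forms}\label{cusp sec}

\subsection{Sheaves on the projective line}
Call a coherent sheaf $E$ on $\mathbb P^1$ {\it nonnegative} if $H^1(E(-1))=0$.
The sections $1,t$ of $\OO(1)=\OO(\infty)$ give two maps
$\iota,\tau:H^0(E(-1))\to H^0(E)$, and a nonnegative sheaf has the resolution
\[
0\to H^0(E(-1))\otimes\OO(-1)\xrightarrow{\ t\iota-\tau\ }H^0(E)\otimes\OO\to E\to0.
\]
This is the classical equivalence between nonnegative sheaves and pairs of linear maps
$(\iota,\tau)$ such that $t\iota-\tau$ is injective over $k(t)$.

Given a datum $\D$, let $\W$ be the sheaf which corresponds to the maps
\[
\iota=(\beta,0),\quad \tau=(\zeta,-\al)\ :\ P\to W\oplus V.
\]
It is a torsion sheaf, $\W=\W_f\oplus\W_\infty$. Here $\W_f$ is the $k[t]$-module given by
the matrix $Z$. The sheaf $\W_\infty$ comes from the summands (b), (c). It is supported at
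$\infty$, and its fibre there is $V$. We have
\begin{equation}\label{local}
P=H^0(\W(-1)),\qquad \la\big(H^0(\W_f(-1))\big)=0.
\end{equation}

A {\it triple} $(E,x,\sigma)$ consists of a nonnegative sheaf $E$ of rank $M$,
a map $x:E\to\W$ which induces an isomorphism of the fibres at $\infty$, and
a linear section $\sigma:V\to H^0(E)$ of the resulting surjection $H^0(E)\to V$.
The sheaf $E$ is then locally free at $\infty$.

\begin{lem}\label{triples}
Solutions of \eqref{supp} are in bijection with isomorphism classes of triples of degree $d$
equipped with a basis of $H^0(E(-1))$. The space $\A_d$ is the space of functions on
triples of degree $d$ such that
\begin{equation}\label{sigma}
f(E,x,\sigma+b)=\psi(\tr\la xb)\,f(E,x,\sigma),\qquad b\in\Hom(V,H^0(E(-1))).
\end{equation}
\end{lem}
\begin{proof}
The basis and $\sigma$ identify $H^0(E(-1))$ with $k^d$ and $H^0(E)$ with $k^d\oplus V$, so that
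$\iota=(1,0)$. Let $e:k^d\to P$ be induced by $x$. Since $x$ commutes with $\iota$, it acts
on $H^0(E)$ by $(u,v)\mapsto(\beta eu+Xv,v)$ for some $X$. It commutes with $\tau$
if and only if $\tau=(T,-\al e)$ with $T$ satisfying \eqref{supp}. Replacing $\sigma$ by
$\sigma+b$ replaces $(T,X)$ by $(T+b\al e,X+\beta eb)$.
\end{proof}

\begin{lem}\label{hecke}
Let $B$ be a set of closed points of the affine line. Suppose that $h\in\HH_r$ vanishes on modules
not supported in $B$, and that $f\in\A_{d+r}$ vanishes on sheaves with torsion at a point of $B$. Then
$\T(h)f$ also vanishes on such sheaves, and on all other sheaves
\begin{equation}\label{hecke formula}
(\T(h)f)(E',x',\sigma)=\sum_{E,\,x}h(E/E')\,f(E,x,\sigma).
\end{equation}
The sum is over the modifications $E\supset E'$ at points of $B$ which are locally free at
these points, and over the extensions $x$ of $x'$.
\end{lem}
\begin{proof}
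Consider the terms $(e',n,Q)$ in the definition of $\T(h)f$ which satisfy \eqref{supp}. They correspond to
inclusions $E'\subset E$ with quotient $Q$, together with an extension $x$ of $x'$ and
a completion of the basis of $H^0(E'(-1))$ to a basis of $H^0(E(-1))$. There are
$q^{dr}|GL_r(k)|$ completions. For a nonzero term we have $\Hom(E/E',E)=0$, so $E$ has no
nontrivial automorphisms which are the identity on $E'$.
\end{proof}

In particular, $\T(hh')=\T(h)\T(h')$ on such functions.

\begin{lem}\label{torsion}
If $f\in\A_d$ vanishes on all sheaves with torsion, then $R'_rf=0$ for all $r\ge1$.
Conversely, let $R'_rf=0$ for all $r\ge1$. Let $E=\Q\oplus E''$, where $\Q\ne0$ is a torsion sheaf,
$x(\Q)=0$, and $E''$ is locally free on the support of $\Q$. Then $f(E,x,\sigma)=0$.
\end{lem}
\begin{proof}
The terms of $(R'_rf)(E'',x'',\sigma'';\Q)$ are values of $f$ on extensions
$0\to\Q\to E\to E''\to0$, where $x$ is the pull-back of $x''$ and $\sigma$ lifts $\sigma''$.
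This gives the first statement. In the second one, all these extensions split, and by
\eqref{sigma} the value of $f$ does not depend on the lift of $\sigma''$. So all terms are equal.
\end{proof}

\subsection{Level structures}\label{level}
Let $F=k(t)$, let $\Ad$ be its ring of adeles, and let $G=GL(V)=GL_M$. For a place $z$ we write
$F_z,\OO_z$ for the completions and $q_z=q^{\deg z}$. Set $\varpi=1/t$.

For each place choose a surjection $x_z:V\otimes\OO_z\to\W_z$, where $x_\infty$
is induced by the inclusion $V\subset H^0(\W)$. Set
\[
K_z=\{g\in G(\OO_z)\ |\ x_zg=x_z\},\qquad K=\prod_zK_z .
\]
Any two surjections onto $\W_z$ differ by an element of $G(\OO_z)$. Hence $G(F)\backslash G(\Ad)/K$
classifies vector bundles $E$ of rank $M$ with a surjection $x:E\to\W$. The point $g$
corresponds to the lattices $g_z(V\otimes\OO_z)$ with the maps $x_zg_z^{-1}$.

Let $L_0=V\otimes\OO_\infty$ and $L=\ker x_\infty\subset\varpi L_0$. Then
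$K_\infty=1+\Hom(L_0,L)$ and $H^0(\W_\infty(-1))=\varpi L_0/\varpi L$. An element
$A\in\Hom(L_0,L)$ induces a map $\bar A:V\to L/\varpi L\subset P$. Set
\[
\theta(1+A)=\psi(\tr\la\bar A).
\]
This is a character of $K_\infty$, since $AA'(L_0)\subset\varpi L$ for $A,A'\in\Hom(L_0,L)$.
For a summand of type (b) we have $L=\varpi L_0$ and $\theta(1+\varpi A)=\psi(-\tr\La A(\infty))$.

For an automorphic representation $\pi$ of $G(\Ad)$ set
\[
\pi[\D,\psi]=\{\phi\in\pi\ |\ \phi(g\kappa)=\theta(\kappa_\infty)\phi(g)\ \text{ for all }\kappa\in K\}.
\]
If some $x_z$ does not exist, we set $\pi[\D,\psi]=0$.

Let $g$ correspond to a pair $(E,x)$ with $E$ nonnegative. Both $g_\infty$ and $\sigma$ map $V$ to
the completed stalk of $E$ at $\infty$, and their difference maps $V$ to the completed stalk of $E(-1)$.
Consider the relation
\begin{equation}\label{dict}
\phi(g)=\psi\big(\tr\la x(g_\infty-\sigma)\big)\,f(E,x,\sigma).
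\end{equation}
By \eqref{local}, the right hand side is independent of $\sigma$ exactly when $f$ satisfies \eqref{sigma}.
It is multiplied by $\theta(\kappa_\infty)$ when $g$ is replaced by $g\kappa$.
So over the nonnegative bundles with surjective $x$, formula \eqref{dict} identifies
functions satisfying \eqref{sigma} with $(K,\theta)$-equivariant functions. This remains true if
$\W_f$ is replaced by another torsion sheaf on the affine line. The factor in \eqref{dict}
does not change under modifications at finite places.

For $\phi\in\pi[\D,\psi]$ we define $\phi_d\in\A_d$ to be the function $f$ of \eqref{dict} on bundles with
surjective $x$, and zero on all other triples. Every bundle has a nonnegative twist, so the sequence
$(\phi_d)$ and the central character determine $\phi$.

\subsection{The $(GL_M,GL_N)$ duality}\label{dual sec}
Let $\pi$ be a unitary cuspidal automorphic representation of $GL_M(\Ad)$. Let $c(\pi_z)$ be
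the conductor exponent of $\pi_z$, and set
\[
c(\pi)=\sum_{z\ne\infty}c(\pi_z)\deg z.
\]
By \cite[Th\'eor\`eme VI.9, Corollaire VII.5]{Laf}, such representations $\pi$ are in bijection with the
irreducible $M$-dimensional $\ell$-adic representations $\rho$ of the Weil group of $F$ which
are almost everywhere unramified and have unitary determinant. The bijection agrees with the
local Langlands correspondence at every place, and $\rho$ is pure of weight zero.
Let $j_*\rho$ be the middle extension of $\rho$ to the affine line, and let $a_r(u)$ be its
trace of geometric Frobenius at $u\in k_r$. If $u$ lies over $z$, then
\begin{equation}\label{L}
L(s,\pi_z)=\exp\sum_{m\ge1}a_{m\deg z}(u)\,q_z^{-ms}/m .
\end{equation}
For the contragredient $\tilde\pi_z$, the numbers $a_r(u)$ are replaced by their complex conjugates.

Assume that $\rho$ is not geometrically a sum of Artin--Schreier sheaves $\LL_\psi(at)$, $a\in\bar k$;
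in the excluded case the Fourier transform has finite support. Then the normalized Fourier
transform of $j_*\rho$ is $j_*\hat\rho$, where $\hat\rho$ is irreducible and pure of weight zero.
Its traces are
\begin{equation}\label{ahat}
\hat a_r(v)=-q^{-r/2}\sum_{u\in k_r}a_r(u)\,\psi(\Tr uv).
\end{equation}
Let $N$ be the rank of $\hat\rho$, and let $\hat\pi$ be the corresponding cuspidal representation of
$GL_N(\Ad)$. If $\mu_1,\dots,\mu_M$ are the slopes of $\rho$ at $\infty$, then
\begin{equation}\label{rank}
N=c(\pi)+\sum_{\mu_i>1}(\mu_i-1),\qquad c(\hat\pi)=\#\{i\ |\ \mu_i\le1\}.
\end{equation}
For these facts see \cite[\S\S1.3, 1.4, 2.3, 2.4]{La1} and \cite[\S\S7.3, 7.4]{K1}.
The second formula in \eqref{rank} is the first one applied to $\hat\rho$. Indeed, if the part of
$\rho$ with slopes greater than one at $\infty$ has rank $m$ and Swan conductor $n$, then by stationary phase
the analogous part of $\hat\rho$ has rank $n-m$ and Swan conductor $n$.

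Call a datum {\it minimal for $\pi$} if $\dim V=M$, $\dim W=N$, and the matrices $Z$ and $\La$ have
sizes $c(\pi)$ and $c(\hat\pi)$. In this case we call the elements of $\pi[\D,\psi]$ {\it newforms}.

\begin{theorem}\label{dual}
\mbox{}
\begin{enumerate}
\item[(i)] Let $\D$ be minimal for $\pi$. For every $\phi\in\pi[\D,\psi]$ there is a unique cusp form
$\hat\phi\in\hat\pi[\D^\vee,\bar\psi]$ such that
\[
q^{-Nd/2}\,\hat\phi_d=(-1)^dq^{-Md/2}\,\F\phi_d\qquad\text{for all }d\ge0.
\]
The map $\phi\mapsto\hat\phi$ is an isomorphism $\pi[\D,\psi]\to\hat\pi[\D^\vee,\bar\psi]$.
\item[(ii)] There is a minimal datum for which these spaces are nonzero.
\end{enumerate}
\end{theorem}

The two parts are proved in Sections \ref{proof i} and \ref{proof ii}.

\begin{cor}\label{isometry}
The restrictions of $\phi$ and $\hat\phi$ to the trivial bundles are Fourier transforms of each other,
as functions on $\Hom(V,W)$ and $\Hom(W,V)$. For every integer $d$, the Petersson norm
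$\sum|\phi(E,x)|^2/|\on{Aut}(E,x)|$, taken over the pairs of degree $d$, is the same for $\phi$ and $\hat\phi$.
\end{cor}
\begin{proof}
The first statement is the case $d=0$ of the theorem. Cusp forms have compact support modulo the centre,
so for large $d$ only nonnegative bundles contribute to the norm. By Lemma \ref{triples}, it is then equal to
$q^{-Md}|GL_d(k)|^{-1}\sum|\phi_d(e,T,X)|^2$, and $\F$ is unitary.
Finally, both norms are periodic in $d$.
\end{proof}

\subsection{Two lemmas}
In the first lemma $z$ is a finite place and $\W_z$ is any quotient of $V\otimes\OO_z$ of finite length $l$.
For $p$-adic fields, the groups $K_z$ and the inequality of the lemma appear in \cite{AKY}.

\begin{lem}\label{gj}
Let $\pi_z$ be an irreducible smooth representation of $GL_M(F_z)$ with $\pi_z^{K_z}\ne0$.
Then $l\ge c(\pi_z)$. If $l=c(\pi_z)$, then the operators \eqref{hecke formula} act on $\pi_z^{K_z}$ by scalars, and
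\[
\sum_{m\ge0}\T(h_{z,m})\,q_z^{-m(s+(M-1)/2)}=L(s,\tilde\pi_z).
\]
\end{lem}
\begin{proof}
Let $J=\Hom(V\otimes\OO_z,\ker x_z)$, and let $\Phi$ be the characteristic function of $1+J$.
The pair $(g(V\otimes\OO_z),x_zg^{-1})$ extends the pair $(V\otimes\OO_z,x_z)$ if and only if $g^{-1}\in1+J$.
Give $K_z$ volume one. Then the matrix element of our series between $w\in\pi_z^{K_z}$ and
$\tilde w\in\tilde\pi_z$ is
\[
I(s)=\int\Phi(A)\,\langle\pi_z(A^{-1})w,\tilde w\rangle\,|\det A|^{s+(M-1)/2}\,d^\times A .
\]
Set $\xi=q_z^{-s}$. By \cite[Theorem 3.3]{GJ}, the ratio $\Xi=I(s)/L(s,\tilde\pi_z)$ is a Laurent
polynomial in $\xi$, and
\[
\epsilon_0\,\xi^{c(\pi_z)}\,\Xi=\frac1{L(1-s,\pi_z)}
\int\hat\Phi(A)\,\langle\pi_z(A)w,\tilde w\rangle\,|\det A|^{1-s+(M-1)/2}\,d^\times A .
\]
Here $\epsilon_0$ is a nonzero constant, and $\hat\Phi$ is the Fourier transform for an additive character of
conductor $\OO_z$.

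The definition of $I(s)$ shows that $\Xi$ is a polynomial in $\xi$ with constant term $\langle w,\tilde w\rangle$.
The function $\hat\Phi$ is supported on the matrices which map $\ker x_z$ into $V\otimes\OO_z$. Their
determinants have valuation at least $-l$. Hence the right hand side is a series in which only the
powers $\xi^i$, $i\le l$, occur. Thus $\deg\Xi\le l-c(\pi_z)$, and both statements follow.
\end{proof}

The second lemma is standard.

\begin{lem}\label{recognize}
Let $\varphi$ be a function on $GL_N(F)\backslash GL_N(\Ad)$ invariant under a compact open subgroup.
Suppose that at almost all places it is an eigenfunction of the spherical Hecke algebra, with the
eigenvalues of $\hat\pi$. Then $\varphi\in\hat\pi$.
\end{lem}
\begin{proof}
Suppose that $\varphi$ has a nonzero constant term along a proper standard parabolic subgroup.
Take a minimal such subgroup, with Levi factor $H$. By the Iwasawa decomposition, after a right translation at the
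exceptional places the constant term restricts to a nonzero cuspidal function on $H(F)\backslash H(\Ad)$.
At a good place $z$, the spherical Hecke algebra of $H$ is finite over that of $GL_N$. So this function
is finite under the centre of $H(F_z)$, and therefore under the centre of $H(\Ad)$.
Thus it is a cusp form on $H$. It follows that the Satake parameters of $\hat\pi$ are almost everywhere those of
a representation induced from a cuspidal representation of $H$. By \cite{Laf} and the Chebotarev theorem
$\hat\rho$ is reducible, a contradiction.

Hence $\varphi$ is cuspidal. By weak approximation it has the central character of $\hat\pi$.
It remains to apply the strong multiplicity one theorem.
\end{proof}

\subsection{Proof of Theorem \ref{dual}(i)}\label{proof i}
Define a character $\chi_\pi$ of the algebra $\HH$ by
\[
\chi_\pi(p_r[u])=q^{r(M-1)/2}\,\overline{a_r(u)},
\]
and define $\chi_{\hat\pi}$ in the same way by $N$ and $\hat a_r$.
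Let $\phi\in\pi[\D,\psi]$ be nonzero. By Lemma \ref{gj}, the length of $\W_z$ is at least $c(\pi_z)$ at
every finite place. Since $\D$ is minimal, all these inequalities are equalities.

\medskip

{\it Step 1. We have $\T(h)\phi_{d+r}=\chi_\pi(h)\,\phi_d$ for all $h\in\HH_r$.}

It suffices to take $h=h_{z,m}$. Evaluate both sides at a triple $(E',x',\sigma)$. If $E'$ has torsion, both
vanish by Lemma \ref{hecke}. If $E'$ is a bundle and $x'$ is surjective, they agree by Lemma \ref{gj}
and \eqref{L}. If $x'$ is not surjective at some place other than $z$, both vanish again.
There remain the bundles for which the image of $x'$ at $z$ is a fixed proper submodule $\W'_z\subset\W_z$.
On such bundles the right hand side vanishes, and the sum \eqref{hecke formula} is a finite sum of
translates of $\phi$ by elements of $G(F_z)$. So this sum is a vector of $\pi$ fixed by the level group of
$\W_z'$. It is zero by Lemma \ref{gj}.

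\medskip

{\it Step 2. The transform.} Set $f_d=(-q^{(N-M)/2})^d\,\F\phi_d\in\A_d(\D^\vee,\bar\psi)$.
By Proposition \ref{power} and \eqref{ahat},
\[
(-q^{(N-M)/2})^r\chi_\pi\big(\widehat{p_r[v]}\big)
=-q^{r(N-1)/2}q^{-r/2}\sum_{u\in k_r}\overline{a_r(u)\psi(\Tr uv)}=\chi_{\hat\pi}(p_r[v]).
\]
Both sides extend to characters of $\HH$. So Theorem \ref{main}, Step 1 and Lemma \ref{torsion} give
\begin{equation}\label{eigen}
\T(h)f_{d+r}=\chi_{\hat\pi}(h)f_d,\qquad R'_rf_{d+r}=0,\qquad h\in\HH_r,\ \ r\ge1.
\end{equation}
We regard $f=(f_d)$ as a function on triples of rank $N$. In Steps 3 and 4, the letter $\W$ denotes the
torsion sheaf of $\D^\vee$. By minimality, $\dim_k\W_f=c(\hat\pi)$.

\medskip

{\it Step 3. Every part of $f$ comes from $\hat\pi$.}
Call a finite place {\it good} if it is outside the support of $\W$ and $\hat\pi$ is unramified there.
By \eqref{eigen} and Lemma \ref{torsion}, $f$ vanishes on sheaves with torsion at a good place.

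Fix a torsion sheaf $\Q$ supported at the remaining finite places, a map $y:\Q\to\W$, and a subsheaf
$\W'\subset\W/y(\Q)$ containing $\W_\infty$. For a nonnegative bundle $E$ with a surjection
$x:E\to\W'$ and a section $\sigma$, set
\[
\varphi(E,x,\sigma)=f(\Q\oplus E,\ y+\tilde x,\ \sigma),
\]
where $\tilde x:E\to\W$ is a lift of $x$. Lifts exist because $\Hom(E,\cdot)$ is exact on torsion sheaves.
For the same reason, two lifts differ by $y\eta$ for some $\eta:E\to\Q$. The automorphism $1+\eta$
of $\Q\oplus E$ changes $\sigma$ by a map to $H^0(\Q(-1))$. By \eqref{local} and \eqref{sigma}, this does not
change the value of $f$. Thus $\varphi$ is well defined. Up to a change of $\sigma$, every triple in the support
of $f$ arises in this way from some $(\Q,y,\W')$.

By \eqref{dict}, we may view $\varphi$ as a function on the part of $GL_N(F)\backslash GL_N(\Ad)$ which
corresponds to nonnegative bundles. By Lemma \ref{hecke} and \eqref{eigen}, it is an eigenfunction of the
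operators \eqref{hecke formula} at all good places. By Lemma \ref{gj} with $l=0$, the eigenvalues are those of $\hat\pi$.
At a good place $z$, one of these operators is the central translation $E\mapsto E(z)$. Its eigenvalue $\omega_z$ is a value of the
central character of $\hat\pi$, so $\omega_z\ne0$. Fix one good place $z$ and extend $\varphi$ to all bundles by
\[
\varphi(E)=\omega_z^{-i}\,\varphi(E(iz)),\qquad i\gg0.
\]
The extension satisfies the same equations, since central translations commute with Hecke operators.
The operators \eqref{hecke formula} and the inverse of the central translation generate the spherical Hecke algebra.
Hence $\varphi\in\hat\pi$ by Lemma \ref{recognize}.

\medskip

{\it Step 4. The support of $f$.}
Suppose that $\varphi\neq0$. Lemma \ref{gj} for $\hat\pi$ gives
\[
\dim_k\W'_f\ \ge\ c(\hat\pi)=\dim_k\W_f .
\]
Therefore $y=0$ and $\W'=\W$. Now Lemma \ref{torsion} shows that $\Q=0$.
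So $f$ is supported on bundles with surjective $x$. Let $\hat\phi$ be the function $\varphi$ for $\Q=0$, $\W'=\W$.
Then $\hat\phi\in\hat\pi[\D^\vee,\bar\psi]$ and $f_d=\hat\phi_d$ for all $d$.

Finally, the Fourier transform of $\hat\rho$ with respect to $\bar\psi$ is $\rho$, and $\D^\vee$ is minimal
for $\hat\pi$. The same construction applied to $(\hat\pi,\D^\vee,\bar\psi)$ gives the inverse map.
\qed

\subsection{Proof of Theorem \ref{dual}(ii)}\label{proof ii}
All local components of $\pi$ are generic. Let $\mathfrak n\subset k[t]$ be the conductor of $\pi$, and let
$Z$ be multiplication by $t$ on $k[t]/\mathfrak n$. Then $\pi_z^{K_z}\ne0$ at all finite places, by the
theorem on new vectors \cite{JPS}. It remains to choose the summands (b) and (c).

By \cite[Theorem 9.7]{Z}, $\pi_\infty$ is parabolically induced from a tensor product of essentially square
integrable representations. Let $\delta$ be one of them, a representation of $GL_m(F_\infty)$. Its
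parameter has a single slope $\mu$, which is equal to the depth of $\delta$, see \cite{ABPS}.
If $\mu=0$, then $\delta$ has a nonzero vector fixed by $1+\varpi\End(L_0)$, where $L_0=\OO_\infty^m$.
If $\mu>0$, then $\delta$ contains a simple type of positive level \cite[\S\S8.4, 8.5]{BK}.
We need only the following consequence. There are a decreasing chain of lattices $L_i$ with
$L_{i+l}=\varpi L_i$, an element $\gamma$ with $\gamma L_i=L_{i-n}$, where $n/l=\mu$, and a vector $w\ne0$ such that
\[
\delta(1+A)\,w=\psi_0(\tr\gamma A)\,w,\qquad A\in\mathfrak P^n .
\]
Here $\mathfrak P^j=\{A\ |\ AL_i\subset L_{i+j}\text{ for all }i\}$ and $\psi_0(\sum a_i\varpi^i)=\psi(a_0)$.
In particular, $w$ is fixed by $1+\mathfrak P^{n+1}$. Write $L_0=V_\delta\otimes\OO_\infty$.

\medskip

Let $\mu\le1$. Then $\delta$ has a nonzero vector fixed by $1+\varpi^2\End(L_0)$; for $\mu>0$ this follows from
$\varpi^2\End(L_0)\subset\mathfrak P^{l+1}$. So $\delta$ has an eigenvector of the group $1+\varpi\End(L_0)$
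with the character $1+\varpi A\mapsto\psi_0(-\tr\La_\delta A)$, for some $\La_\delta\in\End(V_\delta)$.
We attach to $\delta$ the collection of type (b) given by $\La_\delta$.

\medskip

Let $\mu>1$. Set $L=L_n\subset\varpi L_0$ and $J=\Hom(L_0,L)$. Then
$\varpi J\subset\mathfrak P^{n+1}$ and $\mathfrak P^n\subset J$. Decompose $w$ under the abelian group
$(1+J)/(1+\varpi J)$. A nonzero component has the character $1+A\mapsto\psi_0(\tr\gamma'A)$ with
$\gamma'\in\Hom(L,L_0)$. Restricting to $1+\mathfrak P^n$, we get $\gamma'-\gamma\in\mathfrak P^{1-n}$.
Hence $\gamma'L_i=L_{i-n}$. Set
\[
P_\delta=\varpi L_0/\varpi L,\qquad W_\delta=\varpi L_0/L,\qquad\text{so that}\quad L_0/L=W_\delta\oplus V_\delta .
\]
Let $\beta:P_\delta\to W_\delta$ be the projection, and let $(\zeta,-\al):P_\delta\to L_0/L$ be multiplication by $t$.
Let $\la$ be any linear extension to $P_\delta$ of the isomorphism
$\gamma':\ker\beta=L/\varpi L\to V_\delta$.

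The torsion sheaf of this collection is $L_0/L$. It is supported at $\infty$, so the first determinant in (c)
is a nonzero constant. The operator $t\gamma'^{-1}$ maps $L_i$ to $L_{i+n-l}$, so it is nilpotent on
$L_0/\varpi L_0$. This means that $\al\circ(\la|_{\ker\beta})^{-1}$ is nilpotent, and the second determinant in (c) is
also a nonzero constant. We have obtained a collection of type (c) with $\dim W_\delta=m(\mu-1)$.

\medskip

In both cases $\delta$ has an eigenvector $w_\delta$ for the pair $(K_\delta,\theta_\delta)$ which is attached to its
collection in Section \ref{level}. Let $\D$ be the direct sum of these collections and of the one given by $Z$.
By \eqref{rank}, $\D$ is minimal for $\pi$. If $\kappa\in K_\infty$ lies in the parabolic subgroup $\mathsf P$ from which
$\pi_\infty$ is induced, then its diagonal blocks $\kappa_\delta$ lie in $K_\delta$, and
$\theta(\kappa)=\prod\theta_\delta(\kappa_\delta)$. Hence the induced representation contains a
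$(K_\infty,\theta)$-equivariant function supported on $\mathsf PK_\infty$ with the value $\bigotimes w_\delta$ at $1$.
Thus $\pi[\D,\psi]\ne0$.
\qed

\section{The duality for automorphic sheaves}\label{geom sec}

\subsection{The equivalence}
In this section $k$ is algebraically closed. In positive characteristic, a {\it complex} is
a constructible complex of $\Ql$-sheaves, and $\LL$ is the Artin--Schreier sheaf. In characteristic zero, it is
a complex of holonomic $\mathcal D$-modules, and $\LL$ is the exponential module. We use $*$-inverse images
and $!$-direct images.

We return to the setting of \cite{MTV}. Let $M,N\ge1$, and let $\D$ be given by two diagonal matrices $Z$ and $\La$,
each with distinct eigenvalues. Let $\Bun_M^d$ be the stack of vector bundles $E$ on $\mathbb P^1$ of rank $M$ and degree $d$,
equipped with linear forms $x_a:E|_{z_a}\to k$, $a=1,\dots,N$, and with a trivialization modulo $\varpi^2$ at $\infty$.
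A complex on $\Bun^d_M$ is {\it twisted} if it is equivariant under the changes of trivialization $1+\varpi A$
with the character $\LL(-\tr\La A)$.

The diagonal torus of $GL(V)\times GL(W)$ acts on $\Bun_M^d$. A nonempty proper subset of the $M+N$ coordinates
defines a one-parameter subgroup, which scales these coordinates. Call a complex {\it generic} if its $!$-average
over each of these subgroups vanishes. For example, a complex is generic if it is equivariant with respect to $M+N$ Kummer sheaves,
and no nonempty proper subproduct of them is trivial.

Let $\mathcal C^d_M$ be the category of generic twisted complexes on $\Bun_M^d$. Let $\mathcal C_N^d$ be the analogous
category for $\D^\vee$ and $\LL^{-1}$. The Hecke functor $\mathsf H$ sends complexes on $\Bun_M^{d+1}$ to complexes on
$\Bun_M^d\times\mathbb A^1$. It is given by the correspondence of inclusions $E'\subset E$ with $E/E'$ of length one at a
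point $u\in\mathbb A^1$, the level structure on $E'$ being induced from $E$. Let $\F_1$ be the Fourier transform on
$\mathbb A^1$ with the kernel $\LL(-uv)$.

\begin{theorem}\label{geom}
For $d\ge MN\max(M,N)$, the Fourier transform in the variables $T,X$ defines an equivalence of categories
$\F:\mathcal C_M^d\to\mathcal C_N^d$. Up to a cohomological shift,
\[
\mathsf H\circ\F\ \simeq\ (\F\boxtimes\F_1)\circ\mathsf H .
\]
In particular, if $\mathsf H\K_{d+1}\simeq\K_d\boxtimes\mathcal G$, then up to shift
$\mathsf H\F\K_{d+1}\simeq\F\K_d\boxtimes\F_1\mathcal G$.
\end{theorem}

\subsection{Proof of Theorem \ref{geom}}
We use the standard properties of the Fourier transform on vector bundles: it is an equivalence, it commutes
with inverse and direct images on the base, and it interchanges, up to shift, the inverse image under a linear map with the
direct image under its transpose, see \cite[\S1.2]{La1}, \cite{KL}. We also use the following observation.
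If one of our one-parameter subgroups moves a point of a stack by isomorphisms, then every complex is constant
along the orbit. Hence a generic complex has zero stalk at such a point.

\medskip

{\it Step 1.} Let $\mathcal X_d$ be the quotient of the space of all $(e,T,X)$ by $GL_d$. Let $\mathbf A_d$ be the full
subcategory of complexes on $\mathcal X_d$ which are supported on \eqref{supp} and satisfy \eqref{equiv}
with $\LL$ in place of $\psi$. After the Fourier transform, \eqref{equiv} says that the pull-back of $\F\K$ to the space
with the additional variable $b$ is unchanged by tensoring with $\LL(\tr\,(\la e+Y\beta e-\al eS)b)$.
This holds if and only if $\F\K$ is supported on $\al eS=\la e+Y\beta e$. As in Theorem \ref{main}, we conclude that $\F$
is an equivalence between the categories $\mathbf A_d$ for $\D$ and $\D^\vee$. It commutes with the torus action,
so it preserves genericity.

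Define the functors $R_r$ and $R'_r$ by replacing sums with direct images. In the variable $T$, both are
restriction to block triangular matrices followed by the direct image to the diagonal blocks. The orthogonal complement of
a parabolic subalgebra is its nilradical. So the properties above and base change give \eqref{res} up to shift.

\medskip

{\it Step 2. A generic $\K\in\mathbf A_d$ has zero stalks at all sheaves with torsion if and only if $R'_r\K=0$ for all $r\ge1$.}

The ``only if'' part is clear. Conversely, let $E$ have nonzero torsion $\Q$. Suppose first that some $x_a$ does not vanish on the part
$\Q_a$ of $\Q$ at $z_a$. Then we can write $E=\Q_a\oplus E''$ with $x_a(E'')=0$, and choose $\sigma$ with values in $H^0(E'')$.
Scaling $x_a$ has the same effect as scaling $\Q_a$, so the stalk is zero.

Now suppose that $x(\Q)=0$. Consider the affine space of
blocks $n$ in the definition of $R'_r\K$ at $(E/\Q;\Q)$. As in Lemma \ref{torsion}, it is a single orbit of the vector group which changes the lifts of
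the basis and of $\sigma$. The character of this group is trivial. Hence $\K$ is constant on this affine space, and its stalk is a shift of a stalk of
$R'_r\K$.

By Steps 1 and 2, $\F$ is an equivalence between the generic objects of the two categories $\mathbf A_d$ which are
extended by zero from the locus of bundles.

\medskip

{\it Step 3. Objects of $\mathcal C_M^d$ have zero stalks at bundles which are not nonnegative.}

Let $E=\bigoplus\OO(n_i)$, $n_1\ge\dots\ge n_M$, and suppose that $n_i-n_{i+1}>N$ for some $i$. Write $E=E_+\oplus E_-$ accordingly.
A map $E_-\to E_+$ can have an arbitrary restriction to the divisor $2\infty+z_1+\dots+z_N$. The maps vanishing at $\infty,z_1,\dots,z_N$ give
automorphisms of $E$ which change only the trivialization. So the stalk of a twisted complex is zero unless $\La$ preserves $E_+|_\infty$,
that is, unless $E_+|_\infty$ is a coordinate subspace.

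In the latter case replace $E_-$ by the graph of a map $E_-\to E_+$ so that
$E_-|_\infty$ is the complementary coordinate subspace, and $x_a(E_-)=0$ whenever $x_a(E_+)\ne0$. Choose the trivialization
compatible with this decomposition. Then scaling $E_+$ has the same effect as one of our one-parameter subgroups, and the stalk of a generic complex is zero.

Thus $n_i-n_{i+1}\le N$ for all $i$ at a nonzero stalk. Then $n_M\ge d/M-(M-1)N\ge0$. The same argument applies to $\mathcal C^d_N$.

\medskip

{\it Step 4.} A section $\sigma$ defines a trivialization modulo $\varpi^2$. Replacing $\sigma$ by $\sigma+b$ changes it by $1+\varpi A$ with
$A=-\al eb$, and $-\tr\La A=\tr\la eb$. The sections and the trivializations form two torsors under vector groups, over the stack of
nonnegative bundles with the forms $x_a$ and an isomorphism $E|_\infty\simeq V$. We have obtained a map of torsors which respects the
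characters. So the inverse image identifies the two categories of equivariant complexes. Together with Steps 2 and 3, this gives the equivalence
$\mathcal C_M^d\simeq\mathcal C_N^d$.

All the steps apply to complexes depending on a parameter $u\in\mathbb A^1$, and $\mathsf H$ preserves twisted generic complexes.
As in Lemma \ref{hecke}, the correspondence which defines $R_1$ is, over the locus of bundles, an affine bundle over the Hecke correspondence.
Hence $\mathsf H$ is, up to shift, $R_1$ followed by the direct image along $\gl_1/GL_1\to\mathbb A^1$.
The last functor commutes with the Fourier transform, so the formula of the theorem follows from \eqref{res}.
\qed

\end{document}
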